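# Linear stability of rational maps of every degree, modulo rotation fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u:S^2\to S^2$ have degree $d\ge0$ and energy defect $\delta=E(u)-4\pi d$. We prove that if $\delta<8\pi$, then $u=R\Phi$, where $\Phi$ is a single rational map and $R:S^2\to SO(3)$ has controlled energy. For $\delta\le4\pi$ the bound is $\int|\nabla R|^2\le C(d+1)\delta$, with $C$ absolute. The linear rate, the factor $d+1$ and the threshold $8\pi$ are all optimal. We deduce Rupflin's $\delta|\log\delta|$ rigidity theorem with a constant polynomial in $d$. We also determine the local stability constant of Deng, Sun and Wei at every rational map, up to factors polynomial in $d$.

## 1. Introduction

We identify the domain $S^2$ with $\mathbb C\cup\{\infty\}$, with coordinate $z=x+iy$. For $u\in H^1(S^2,S^2)$ put
$$E(u;U)=\frac12\int_U|\nabla u|^2,\qquad j(u)=u\cdot(u_x\times u_y),\qquad d=\deg u=\frac1{4\pi}\int j(u).$$
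After a reflection we may assume $d\ge0$. The defect $\delta(u)=E(u;S^2)-4\pi d$ is nonnegative. It vanishes exactly on the set $\mathrm{Rat}_d$ of rational maps $\sigma\circ f$, where $f$ is a rational function of degree $d$ and $\sigma(w)=(2w,1-|w|^2)/(1+|w|^2)$.

We write $\|\cdot\|$ for the $L^2$ norm, and
$$\operatorname{dist}(u,\mathrm{Rat}_d)=\inf_{\Phi\in\mathrm{Rat}_d}\|\nabla(u-\Phi)\|.$$
**Throughout, $C$ and $c$ are positive absolute constants. In particular they do not depend on $d$.**

### Previous results

For $d=1$, Bernand-Mantel, Muratov and Simon [BMS] proved $\operatorname{dist}^2\le C\delta$. Other proofs are due to Hirsch–Zemas [HZ] and Topping [T2].

Deng, Sun and Wei [DSW] proved a linear estimate in a neighbourhood of any compact subset of $\mathrm{Rat}_d$. Their constant and neighbourhood depend on the subset in an unspecified way. Using one family of degree 2, they showed that the constant cannot be uniform. They conjectured that $\operatorname{dist}^2\le C(d)\,\delta(1+|\log\delta|)$.

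Rupflin [R] showed that for $d\ge2$ the distance to $\mathrm{Rat}_d$ need not even tend to zero with $\delta$. She proved the following substitute, which is the strongest result for general degree that I know of. (See [RW] for a recent account, and for degree one maps from surfaces of positive genus.)

**Theorem** ([R, Theorem 1.1]). *For every $\alpha<\infty$ and $d\ge1$ there is $C(d,\alpha)$ with the following property. For every $u$ of degree $d$ there are rational maps $\omega_i$, of positive degrees summing to $d$, and a partition of $S^2$ into domains $U_i$ bounded by circles, such that*
$$\int_{U_i}|\nabla(u-\omega_i)|^2\le C(d,\alpha)\,\delta(1+|\log\delta|).$$
*Moreover, $\|\nabla\omega_i\|_{L^2(S^2\setminus U_i)}$ and the oscillation of $\omega_i$ on each component of $S^2\setminus U_i$ are at most $C(d,\alpha)\delta^\alpha$.*

She also showed that the logarithm cannot be removed from this statement.

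### New results

We identify a notion of distance whose square is *equivalent* to the defect. Let $\mathcal G=H^1(S^2,SO(3))$, acting on maps pointwise, and set
$$\mathcal D(u)=\inf\{\|\nabla R\|^2:\ u=R\Phi,\ R\in\mathcal G,\ \Phi\in\mathrm{Rat}_d\}.$$
Matrices carry the Hilbert–Schmidt norm.

**Theorem 1.**

(a) *If $u$ has degree $d\ge0$ and $\delta(u)<8\pi$, then*
$$2\delta(u)\le\mathcal D(u)\le C(d+1)\operatorname{artanh}^2\sqrt{\delta(u)/8\pi}.$$
*In particular, $2\delta(u)\le\mathcal D(u)\le C(d+1)\delta(u)$ whenever $\delta(u)\le4\pi$.*

(b) *For each $d\ge1$ there are maps $u_t$ of degree $d$ with $0<\delta(u_t)\to0$ and $\mathcal D(u_t)\ge c\,d\,\delta(u_t)$.*

(c) *For each $d\ge0$, $\mathcal D$ is unbounded on the maps of degree $d$ with $\delta<8\pi$.*

For $d=0$, part (a) is a version of Hélein's moving frame lemma [H]; compare [PT]. For general $d$, the defect takes the place of the energy in that lemma.

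The main step is a conformally invariant Łojasiewicz inequality. Let
$$\mathcal T(u)=\sup\Big\{\int\langle u\times\nabla u,\nabla\xi\rangle:\ \xi\in C^\infty(S^2,\mathbb R^3),\ \|\nabla\xi\|\le1\Big\}.$$
This is the $\dot H^{-1}$ norm of $u\times\Delta u$.

**Theorem 2.** *If $u$ has degree $d\ge0$ and $\delta=\delta(u)<8\pi$, then*
$$\sqrt\delta\,\Big(1-\frac\delta{8\pi}\Big)\le C\sqrt{d+1}\;\mathcal T(u).$$

The inequalities of [T1] and [R, Proposition 2.1] use instead the $L^2$ norm of the tension field $\tau_g$ for particular metrics $g$, with logarithmic factors in the case of [R]. For every conformal metric $g$, Poincaré's inequality gives $\mathcal T(u)^2\le\lambda_1(g)^{-1}\|\tau_g(u)\|^2_{L^2(g)}$. So Theorem 2 treats all conformal metrics at once.

The next two theorems concern the usual $\dot H^1$ distance. An *annulus* is the complement in $S^2$ of two disjoint closed round discs, called its *sides*. It is Möbius equivalent to some $\{1<|z|<e^m\}$, and $m$ is its *length*.

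Let $\ell_\theta(v)$ be the supremum of the lengths of annuli both of whose sides carry $v$-energy at least $\theta$, or $0$ if there are none. This is Möbius invariant. It is finite, because a long annulus has a side of small radius. Put $\ell=\ell_{2\pi}$.

**Theorem 3.** *Let $d\ge1$.*

(a) *If $u$ has degree $d$, and $v\in H^1(S^2,S^2)$ satisfies $\|\nabla(u-v)\|\le\frac12$, then*
$$\operatorname{dist}^2(u,\mathrm{Rat}_d)\le Cd^2(1+\ell(v))\,\delta(u).$$

(b) *For $\Phi\in\mathrm{Rat}_d$, let $\kappa(\Phi)$ be the limit superior of $\operatorname{dist}^2(u,\mathrm{Rat}_d)/\delta(u)$ as $u\to\Phi$ in $H^1$ with $\delta(u)>0$. Then*
$$c\,d^{-2}(1+\ell(\Phi))\le\kappa(\Phi)\le Cd^2(1+\ell(\Phi)).$$

(c) *$\kappa$ is bounded on a subset of $\mathrm{Rat}_d$ if and only if that subset is relatively compact modulo Möbius transformations of the domain.*

With $v$ rational, (a) gives the local estimate of [DSW] with an explicit constant, on a neighbourhood of universal size. With $v=u$, it is an estimate by a single rational map that holds for every $u$. Part (b) extends the counterexample of [DSW] to every degenerating family in every degree.

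**Theorem 4.** *Let $u$ have degree $d\ge1$ and defect $\delta>0$, and let $0<\eta\le\min(\delta,\frac12)$. There are disjoint circles cutting $S^2$ into domains $U_i$, and rational maps $\omega_i$ of positive degrees summing to $d$, such that*
$$\sum_i\int_{U_i}|\nabla(u-\omega_i)|^2\le Cd^3\,\delta\,\log(d/\eta).$$
*Moreover, $\|\nabla\omega_i\|_{L^2(S^2\setminus U_i)}\le\eta$, and $\omega_i$ has oscillation at most $\eta$ on each component of $S^2\setminus U_i$.*

For $\alpha\ge1$, the choice $\eta=\min(\delta,\frac12)^\alpha$ gives Rupflin's theorem with $C(d,\alpha)=C\alpha d^3\log(2d)$. I do not claim that the powers of $d$ in Theorems 3 and 4 are optimal.

Section 8 extends the linear estimate of Theorem 1 to maps with small defect into $\mathbb{CP}^n$ and complex Grassmannians, with constants independent of the dimension.

Deducing stability from a Łojasiewicz inequality is the strategy of [T2, R]. We replace their flows by a penalised minimisation in the spirit of Ekeland's principle. The use of the current $u\times\nabla u$ together with Wente's estimates is standard in regularity theory [H].

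### Classical tools

* **Density** [SU]. Smooth maps are dense in $H^1(S^2,N)$ for every closed manifold $N$.
* **Isoperimetric inequality** [W, BC]. For $f\in C^\infty(S^2,\mathbb R^3)$, $\ |\int f\cdot(f_x\times f_y)|\le(32\pi)^{-1/2}\|\nabla f\|^3$.
* **Banach's theorem** [B]. A bounded symmetric trilinear form $T$ on a real Hilbert space has norm $\sup_{|f|=1}|T(f,f,f)|$.
* **Wente's estimate** [W, BC]. If $\Delta h=f_xg_y-f_yg_x$ on a disc and $h=0$ on its boundary, then $\|h\|_\infty\le C\|\nabla f\|\|\nabla g\|$.
* **Trudinger's inequality** [Tr]. For $r\ge2$, $\|f-\bar f\|_{L^r(S^2)}\le C\sqrt r\,\|\nabla f\|$, where $\bar f$ is the mean of $f$.
* **Hersch's lemma** [He]. A finite non-atomic measure on $S^2$ can be moved by a Möbius transformation so that its barycentre is $0$.

## 2. Proof of Theorem 2

We write an $\mathbb R^3$-valued one-form as $X=(X_1,X_2)$. Set $X^\perp=(-X_2,X_1)$ and $\operatorname{curl}X=\partial_xX_2-\partial_yX_1$. Cross products of a vector with a one-form are taken componentwise. The $L^2$ norms of one-forms and the $L^1$ norms of Laplacians are conformally invariant, so we may compute them in the plane.

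For $\nu\in S^2$, let $\top$ denote projection onto the plane orthogonal to $\nu$. Then
$$\Pi_\nu X=\tfrac12\big(X_1^\top+\nu\times X_2,\ X_2^\top-\nu\times X_1\big)$$
is the orthogonal projection onto $\{X:\nu\times X=X^\perp\}$. The antiholomorphic part of $\nabla u$ is
$$H=H_u=\Pi_u\nabla u=\tfrac12(u_x+u\times u_y,\ u_y-u\times u_x).$$
It satisfies
$$H_1=u\times H_2,\qquad H_2=-u\times H_1,\qquad |H|^2=\tfrac12|\nabla u|^2-j(u),\qquad \|H\|^2=\delta(u).\tag{1}$$

Define the symmetric bilinear map $J(X,Y)=X_1\times Y_2+Y_1\times X_2$. Then
$$|J(X,Y)|\le|X||Y|,\qquad |J(H,H)|=|H|^2.\tag{2}$$
The equality holds because $H_1$ and $H_2$ are orthogonal and have the same length.

An $L^1$ bound on $\Delta f$ does not control $\|\nabla f\|$, but it does control Jacobians. The following elementary lemma is in the spirit of the Michael–Simon inequality and of Maz'ya's $L^1$ estimates [M].

**Lemma 5.** *For $f,g\in C^\infty(S^2,\mathbb R^3)$,*
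$$\|J(\nabla f,\nabla g)\|_1\le\tfrac14\|\Delta f\|_1\|\Delta g\|_1.$$

*Proof.* In the plane, $\Delta f=O(|z|^{-4})$ and $\nabla f\to0$ at infinity. Hence
$$\nabla f(z)=\frac1{2\pi}\int\nabla_z\log|z-\zeta|\,\Delta f(\zeta)\,d\zeta,$$
and likewise for $g$. Therefore
$$J(\nabla f,\nabla g)(z)=\frac1{4\pi^2}\iint\det\big(\nabla_z\log|z-\zeta|,\nabla_z\log|z-\zeta'|\big)\;\Delta f(\zeta)\times\Delta g(\zeta')\,d\zeta\,d\zeta'.$$

Fix $\zeta\ne\zeta'$. Let $\theta,\theta'$ be the angles at $\zeta,\zeta'$ of the triangle with vertices $\zeta,\zeta',z$. By the Cauchy–Riemann equations, the determinant is, up to sign, the Jacobian of $z\mapsto(\theta,\theta')$. This map sends each half-plane bounded by the line through $\zeta,\zeta'$ diffeomorphically onto
$$\{\theta,\theta'>0,\ \theta+\theta'<\pi\},$$
which has area $\pi^2/2$. So the determinant has $L^1(dz)$ norm $\pi^2$, and Fubini's theorem finishes the proof. ∎

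**Lemma 6.** *If $b,h\in C^\infty(S^2,\mathbb R^3)$ and $\Delta h=J(\nabla b,\nabla b)$, then $\|\nabla h\|^2\le\|\nabla b\|^4/8\pi$.*

*Proof.* Integration by parts shows that $T(f,g,k)=\int f\cdot J(\nabla g,\nabla k)$ is symmetric and depends only on the gradients of its arguments. The isoperimetric inequality gives $|T(f,f,f)|\le(8\pi)^{-1/2}\|\nabla f\|^3$. Banach's theorem, applied on the span of $b$ and $h$ modulo constants, then gives
$$\|\nabla h\|^2=-T(h,b,b)\le(8\pi)^{-1/2}\|\nabla h\|\|\nabla b\|^2.\qquad∎$$

*Proof of Theorem 2.* The degree, $\delta$ and $\mathcal T$ are continuous on $H^1(S^2,S^2)$. So we may assume that $u$ is smooth and $\delta>0$. Take the Hodge decomposition on $S^2$,
$$H=\nabla b+\nabla^\perp a,\qquad A:=\|\nabla a\|,\qquad A^2+\|\nabla b\|^2=\delta.$$
Since $\Delta a=\operatorname{curl}H=-\frac12\operatorname{div}(u\times\nabla u)$, we have $A=\frac12\mathcal T(u)$.

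**An equation for $b$.** By (1),
$$\Delta b=\operatorname{div}H=u\times\operatorname{curl}H+u_x\times H_2-u_y\times H_1.$$
The form $G=\nabla u-H$ is tangent to the sphere and satisfies $G_2=u\times G_1$. By the Jacobi identity,
$$G_1\times H_2-G_2\times H_1=-u\times(G_1\times H_1)=0.$$
It follows that
$$\Delta b=u\times\Delta a+2H_1\times H_2=\operatorname{div}(u\times\nabla a)-u_x\times a_x-u_y\times a_y+J(H,H).\tag{3}$$

**Splitting $b$.** Write $b=p+h+q$, where $p$ and $h$ solve
$$\Delta p=\operatorname{div}(u\times\nabla a),\qquad \Delta h=J(\nabla b,\nabla b)$$
on $S^2$. Both right-hand sides have integral zero, so solutions exist. By (2) and Lemma 6,
$$\|\nabla p\|\le A,\qquad\|\Delta h\|_1\le\delta,\qquad\|\nabla h\|^2\le\delta^2/8\pi.$$
By (3),
$$\Delta q=-u_x\times a_x-u_y\times a_y+J(\nabla^\perp a,H+\nabla b).$$
Since $\|\nabla u\|^2=8\pi d+2\delta$ and $\delta<8\pi$, this gives
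$$F:=\|\Delta q\|_1\le A\big(\|\nabla u\|+2\sqrt\delta\big)\le C\sqrt{d+1}\,A.$$

**Conclusion.** Put $Y=\nabla(h+q)$. Then $\|H-Y\|\le2A\le2\sqrt\delta$, so $\|H+Y\|\le4\sqrt\delta$. We have
$$J(H,H)=J(\nabla h,\nabla h)+J(\nabla q,\nabla(2h+q))+J(H-Y,H+Y).$$
Take $L^1$ norms, using Lemma 5 for the middle term on the right and (2) for the others:
$$\delta\le\frac{\delta^2}{8\pi}+\frac14F(2\delta+F)+8A\sqrt\delta.$$
With $B=\sqrt{d+1}\,A$, this gives $\delta(1-\delta/8\pi)\le C(B\sqrt\delta+B^2)$. If $B\le\sqrt\delta$, divide by $\sqrt\delta$ to obtain the theorem. If $B>\sqrt\delta$, the theorem is immediate. ∎

## 3. Proof of Theorem 1(a)

For $R\in\mathcal G$, define the one-form $\Omega=\Omega_R$ by $R^{-1}(\partial_iR)v=\Omega_i\times v$ for $v\in\mathbb R^3$. Then
$$|\nabla R|^2=2|\Omega|^2,\qquad\nabla(Ru)=R(\nabla u+\Omega\times u).$$
Direct computation gives
$$\operatorname{curl}\Omega=-\Omega_1\times\Omega_2,\qquad j(Ru)=j(u)-\operatorname{curl}(\Omega\cdot u).\tag{4}$$
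For $H^1$ maps these identities hold, by density, when tested against Lipschitz functions on $S^2$. In particular $\deg(Ru)=\deg u$. Also,
$$H_{Ru}=R\big(H_u+\Pi_u(\Omega\times u)\big),\qquad\delta(Ru)=\|H_u+\Pi_u(\Omega\times u)\|^2.\tag{5}$$

Since $\|\nabla(R^{-1})\|=\|\nabla R\|$, the quantity $\mathcal D(u)$ is the infimum of $2\|\Omega_R\|^2$ over all $R$ for which $Ru$ is rational. For such $R$, (5) gives $\delta(u)\le\|\Omega_R\|^2$. This proves the lower bound.

For the upper bound, let $\Lambda$ be an absolute constant to be chosen. Put
$$\varphi(s)=\Lambda\sqrt{d+1}\,\operatorname{artanh}\sqrt{s/8\pi}\quad\text{for }0\le s<8\pi,$$
and $\varphi(s)=\infty$ for $s\ge8\pi$. We minimise
$$I(R)=\varphi(\delta(Ru))+\|\Omega_R\|$$
over $\mathcal G$. Note that $I(\mathrm{Id})=\varphi(\delta(u))<\infty$.

A minimising sequence is bounded in $H^1$. A subsequence converges weakly in $H^1$ and almost everywhere to some $R\in\mathcal G$. The associated forms then converge weakly in $L^2$ to $\Omega_R$. By (5), both terms of $I$ are lower semicontinuous under this convergence. So $R$ is a minimiser.

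Let $v=Ru$, so that $\delta(v)<8\pi$, and suppose that $\delta(v)>0$. For $\xi\in C^\infty(S^2,\mathbb R^3)$ let $Q_t=\exp(t\,\xi\times\cdot)$. Then
$$\Omega_{Q_t}=t\nabla\xi+O(t^2),\qquad\Omega_{Q_tR}=\Omega_R+R^{-1}\Omega_{Q_t}.$$
Consequently
$$\|\Omega_{Q_tR}\|\le\|\Omega_R\|+|t|\|\nabla\xi\|+O(t^2),\qquad\delta(Q_tv)=\delta(v)+t\int\langle v\times\nabla v,\nabla\xi\rangle+O(t^2).$$
Minimality, for both signs of $t$, gives $\varphi'(\delta(v))\,\mathcal T(v)\le1$. On the other hand,
$$\varphi'(s)=\frac{\Lambda\sqrt{d+1}}{2\sqrt{8\pi s}\,(1-s/8\pi)},$$
so Theorem 2 gives $\varphi'(\delta(v))\,\mathcal T(v)\ge c\Lambda$. For large $\Lambda$ this is a contradiction.

Hence $\delta(v)=0$, so $Ru$ is rational. Finally, $\|\Omega_R\|\le I(\mathrm{Id})=\varphi(\delta(u))$. ∎

## 4. Sharpness

### Proof of Theorem 1(b)

The example is suggested by the Jorge–Meeks minimal surfaces, whose Gauss map is $z^d$. Let $\Phi=\sigma(z^d)$, and define
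$$b=(\bar z,0),\ \ \nu=e_3\quad\text{for }|z|\le1,\qquad\qquad b=(1/z,0),\ \ \nu=-e_3\quad\text{for }|z|>1.$$
Then $b:S^2\to\mathbb C\times\mathbb R$ is Lipschitz, $|b|\le1$, $\|\nabla b\|^2=4\pi$ and $\Pi_\nu\nabla b=\nabla b$. Also $|\Phi-\nu|\le2\min(|z|^d,|z|^{-d})$. So the nonzero form $Z=\Pi_\Phi\nabla b$ satisfies
$$\varepsilon^2:=\|\nabla b-Z\|^2\le C\int|\Phi-\nu|^2|\nabla b|^2\le\frac Cd,\qquad\|Z\|^2=4\pi-\varepsilon^2.$$

For small $t>0$ let $u_t=(\Phi+tb)/|\Phi+tb|$. In this proof the $O(\cdot)$ terms may depend on $d$. In $W^{1,\infty}$ we have $u_t=\Phi+tV+O(t^2)$, where $V=b-(b\cdot\Phi)\Phi$.

Since $H_{u_t}\cdot u_t=0$ and $H_\Phi=0$, the $t$-derivative of $H_{u_t}$ at $t=0$ is tangent to the sphere at $\Phi$. The terms $V\times\Phi_x$ and $V\times\Phi_y$ appearing in that derivative are normal. So the derivative equals $\Pi_\Phi\nabla V=Z$, and
$$H_{u_t}=tZ+O(t^2),\qquad\delta(u_t)=t^2\|Z\|^2+O(t^3).$$

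Suppose that $Ru_t$ is rational, and put $Z_t=\Pi_{u_t}\nabla b=Z+O(t)$. By (5) and the identity $u_t\times Z_t=Z_t^\perp$,
$$\int\langle H_{u_t},\nabla b\rangle=-\int\langle\Omega\times u_t,Z_t\rangle=-\int\langle\Omega,Z_t^\perp\rangle.$$
By (4),
$$\Big|\int\langle\Omega,\nabla^\perp b\rangle\Big|=\Big|\int b\cdot(\Omega_1\times\Omega_2)\Big|\le\|\Omega\|^2.$$
Set $m_t=(\mathcal D(u_t)/2)^{1/2}$. Taking the infimum over $R$, we obtain
$$t\|Z\|^2+O(t^2)\le m_t^2+(\varepsilon+O(t))\,m_t.$$
By part (a), $m_t=O(t)$. Hence $t\|Z\|^2\le\varepsilon m_t+O(t^2)$, and
$$\liminf_{t\to0}\frac{\mathcal D(u_t)}{\delta(u_t)}\ge\frac{2(4\pi-\varepsilon^2)}{\varepsilon^2}.$$
This is at least $cd$ for large $d$. For bounded $d$, use $\mathcal D\ge2\delta$. ∎

### Proof of Theorem 1(c)

Let $f$ be a rational function of degree $d+1$ with a simple zero at $0$. For small $\varepsilon$, $f$ maps the component $D$ of $\{|f|<\varepsilon\}$ containing $0$ conformally onto $\{|w|<\varepsilon\}$. Put $u=\sigma(f)$ outside $D$ and $u=\sigma(\varepsilon^2/\bar f)$ in $D$.

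The map $u$ is Lipschitz. On $D$ it is anticonformal and covers once a cap of area $4\pi/(1+\varepsilon^2)$. Hence
$$\deg u=d,\qquad\delta(u)=\frac{8\pi}{1+\varepsilon^2}<8\pi.$$

Let $\chi=0$ outside $D$, and $\chi=\min\{1,\log(\varepsilon/|f|)/|\log\varepsilon|\}$ in $D$. Then $\|\nabla\chi\|^2=2\pi/|\log\varepsilon|$ and $\int\chi\,j(u)\le-2\pi$. If $Ru$ is rational, (4) gives
$$0\le\int\chi\,j(Ru)\le-2\pi+\|\nabla\chi\|\|\Omega\|.$$
Therefore $\mathcal D(u)\ge4\pi|\log\varepsilon|$. ∎

## 5. Three lemmas on rational maps

The first lemma is a weak form of a classical inequality of Dufresnoy.

**Lemma 7.** *Let $f$ be meromorphic on $B=B(z_0,r)$, let $\Phi=\sigma(f)$, and suppose $E(\Phi;B)\le3\pi$. Then $r^2|\nabla\Phi(z_0)|^2\le C\,E(\Phi;B)$.*

*Proof.* Scale so that $B$ is the unit disc. The functions in question form a normal family. Otherwise Zalcman's lemma would give a nonconstant meromorphic function on $\mathbb C$ with energy at most $3\pi$, whereas Picard's theorem forces energy at least $4\pi$.

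By Marty's theorem, $|\nabla\Phi|\le C$ on $B(0,\frac12)$. Rotate the target so that $f(0)=0$. Then $|f|\le1$ on $B(0,c)$, and the mean value inequality for $|f'|^2$ gives the claim. ∎

Fix a small absolute constant $\varepsilon_0\in(0,1)$. Call a circle an *$L$-neck* of a rational map $\Phi$ if, in some Möbius coordinate $z$, it is the unit circle and
$$E\big(\Phi;\{e^{-L}<|z|<e^L\}\big)\le\varepsilon_0.$$
By the pigeonhole principle:

> **(P)** Let $\Phi\in\mathrm{Rat}_d$ and $N=\lceil4\pi d/\varepsilon_0\rceil$. Every annulus of length at least $2LN$ contains a concentric annulus of length $2L$ with $\Phi$-energy at most $\varepsilon_0$.

**Lemma 8.** *Consider an $L$-neck of $\Phi=\sigma(f)$ with $L\ge4$. Rotate the target so that $f(1)=0$. Then*
$$|f|+|zf'|\le Ce^{-L/2}\qquad\text{on }\{e^{-L/2}\le|z|\le e^{L/2}\}.$$

*Proof.* Let $\mathcal A=\{e^{1-L}\le|z|\le e^{L-1}\}$. Apply Lemma 7 in the coordinate $\log z$. It shows that the two boundary circles of $\mathcal A$ are mapped into two caps of radius $C\sqrt{\varepsilon_0}$.

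The complement of these caps is connected, so its points all have the same number of preimages in $\mathcal A$, counted with multiplicity. This number is zero, since the energy is at most $\varepsilon_0$. So the connected set $\Phi(\mathcal A)$ lies in the union of the two caps, and has diameter at most $C\sqrt{\varepsilon_0}$.

For small $\varepsilon_0$ it follows that $|f|\le1$ on $\mathcal A$. The Laurent coefficients of $f$ then satisfy $|c_n|\le e^{-|n|(L-1)}$. Together with $f(1)=0$, this proves the lemma. ∎

**Lemma 9.** *Let $\Phi\in\mathrm{Rat}_d$ with $d\ge1$. After a Möbius transformation of the domain,*
$$\log\max|\nabla\Phi|\le C+\ell_{3\pi}(\Phi)\tag{6}$$
*in the round metric. Moreover, for each $R\in\mathcal G$ there is $R_0\in SO(3)$ with*
$$\int|R-R_0|^2|\nabla\Phi|^2\le Cd\,(1+\ell_{3\pi}(\Phi))\,\|\nabla R\|^2.\tag{7}$$

*Proof.* If $d=1$, we make $\Phi$ an isometry. If $d\ge2$, we use Hersch's lemma to give the energy measure barycentre $0$. Let $M=\max|\nabla\Phi|$, and choose a stereographic coordinate $z$ centred at a maximum point.

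The height function $(1-|z|^2)/(1+|z|^2)$ has mean zero for the energy measure. It exceeds $\frac35$ on $\{|z|<\frac12\}$ and is at least $-1$ everywhere. So $\{|z|\ge\frac12\}$ carries at least $\frac38$ of the energy, hence at least $3\pi$. By Lemma 7, the disc $\{|z|\le C/M\}$ also carries at least $3\pi$. Thus either $M\le2C$ or $\ell_{3\pi}(\Phi)\ge\log(M/2C)$. This proves (6).

Both sides of (7) are Möbius invariant, so we keep this normalisation. Let $R_0$ be a rotation nearest to the mean $\bar R$. Then $|R-R_0|\le2|R-\bar R|$. For $r\ge1$, the inequalities of Hölder and Trudinger give
$$\int|R-R_0|^2|\nabla\Phi|^2\le(8\pi d)^{1-1/r}\Big(M^2\int_{S^2}|R-R_0|^{2r}\Big)^{1/r}\le Cd\,rM^{2/r}\|\nabla R\|^2.$$
Take $r=1+\log M$, noting that $M\ge\sqrt2$. ∎

## 6. Proof of Theorem 3

### Part (a)

We always have $\operatorname{dist}^2(u,\mathrm{Rat}_d)\le32\pi d+4\delta$. This settles the case $\delta\ge c/d$.

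If $\delta<c/d$ with $c$ small, Theorem 1 gives $u=R\Phi$ with $\|\nabla R\|^2\le Cd\delta\le\frac1{16}$. Pointwise, $\big||\nabla u|-|\nabla\Phi|\big|\le|\nabla R|$. So any disc $D$ with $E(\Phi;D)\ge3\pi$ satisfies
$$\|\nabla v\|_{L^2(D)}\ge\sqrt{6\pi}-\tfrac34>\sqrt{4\pi}.$$
Hence $\ell_{3\pi}(\Phi)\le\ell(v)$. Since
$$|\nabla(u-R_0\Phi)|\le|\nabla R|+|R-R_0||\nabla\Phi|,$$
estimate (7) proves (a).

### Part (b)

The upper bound is (a) with $v=\Phi$. For the lower bound, recall from [BMS, DSW] the identity
$$2\delta(u)=\|\nabla(u-\Psi)\|^2-\int|u-\Psi|^2|\nabla\Psi|^2\qquad(\Psi\in\mathrm{Rat}_d).$$
It follows by testing $-\Delta\Psi=|\nabla\Psi|^2\Psi$ with $u-\Psi$, and it shows that $\kappa(\Phi)\ge2$. So we may assume that $\ell(\Phi)/d$ exceeds a large absolute constant.

**Choice of a neck.** By (P), $\Phi=\sigma(f)$ has an $L$-neck with $L\ge c\,\ell(\Phi)/d$, such that both sides of the annulus $\{e^{-L}<|z|<e^L\}$ carry energy at least $2\pi$. In particular $L$ is large. Normalise as in Lemma 8, and set
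$$D_\pm=\{\pm\log|z|>L/4\},\qquad D'_\pm=\{\pm\log|z|\ge L/2\},\qquad\mathcal A=\{|\log|z||\le L/2\}.$$
Then $|f|\le\frac1{100}$ on $\mathcal A$.

On each of $D'_\pm$, the function $f$ takes every value $w$ with $|w|>\frac1{100}$. Otherwise, by the argument principle, it would omit all these values. Stokes' theorem and Lemma 8 would then bound the energy on that disc by $C\oint|f||df|\le Ce^{-L}<2\pi$.

**The test maps.** Let $Q_t$ be the rotation by angle $t$ given by
$$w\mapsto\frac{w+\tau}{1-\tau w},\qquad\tau=\tan(t/2).$$
Let $\chi=0$ on $D_-$ and $\chi=1$ on $D_+$, with $\chi$ affine in $\log|z|$ in between. Put $u_t=Q_{t\chi}\Phi$. Then $u_t\to\Phi$ in $H^1$, and by (5),
$$\delta(u_t)\le t^2\|\nabla\chi\|^2=4\pi t^2/L.$$

We claim that for small $t>0$ and every $\Psi=\sigma(g)\in\mathrm{Rat}_d$,
$$t\le C\sqrt d\,\rho,\qquad\text{where }\rho=\|\nabla(u_t-\Psi)\|.\tag{8}$$
This implies $\delta(u_t)>0$ and $\kappa(\Phi)\ge cL/d\ge c\,\ell(\Phi)/d^2$, as required. To prove (8) we may assume $\sqrt d\,\rho\le t$.

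**$\Psi$ is uniformly close to $u_t$ on $D'_\pm$.** Rational maps satisfy $\Delta\Phi=-J(\nabla\Phi,\nabla\Phi)$. So $W=\Psi-\Phi$ solves
$$\Delta W=-J(\nabla W,\nabla\Psi+\nabla\Phi),\qquad\|\nabla W\|_{L^2(D_-)}\le\rho.$$
By Wente's estimate, $W$ differs on $D_-$ by at most $C\sqrt d\,\rho$ from the harmonic extension of its boundary values. That extension has Dirichlet integral at most $\rho^2$. Hence $\operatorname{osc}_{D'_-}W\le C\sqrt d\,\rho$.

Let $W_0$ be any value of $W$ on $D'_-$. Since $\Phi(D'_-)$ omits at most a small cap, there is $z\in D'_-$ with $\Phi(z)\cdot W_0\ge|W_0|/2$. Then
$$1+|W_0|/2\le|\Phi(z)+W_0|\le|\Psi(z)|+\operatorname{osc}_{D'_-}W,$$
so $|W_0|\le2\operatorname{osc}_{D'_-}W$. The same argument applies on $D_+$, with $Q_t\Phi$ in place of $\Phi$. Thus
$$|\Psi-\Phi|\le C\sqrt d\,\rho\ \text{ on }D'_-,\qquad|\Psi-Q_t\Phi|\le C\sqrt d\,\rho\ \text{ on }D'_+.\tag{9}$$

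**Comparison across the neck.** For small $t$, (9) gives $|g|\le\frac1{10}$ on $\partial\mathcal A$. Also $E(\Psi;\mathcal A)\le\varepsilon_0+o(1)<2\pi$. If $g$ had a pole in $\mathcal A$, it would cover $\{|w|>\frac1{10}\}$, which has area greater than $2\pi$. So $g-f$ is holomorphic on $\mathcal A$, and it has the same mean on the two boundary circles.

By (9), the mean on the inner circle has modulus at most $C\sqrt d\,\rho$. The mean on the outer circle is within $C\sqrt d\,\rho$ of the mean of
$$\frac{f+\tau}{1-\tau f}-f=\tau\,\frac{1+f^2}{1-\tau f},$$
whose real part is at least $t/4$. This proves (8).

### Part (c)

By (b), $\kappa$ is bounded on a set exactly when $\ell$ is. If $\ell$ is bounded, so is $\ell_{3\pi}\le\ell$. Then (6) and the Arzelà–Ascoli theorem give relative compactness modulo Möbius transformations.

Conversely, on a compact subset of $\mathrm{Rat}_d$ the gradients are uniformly bounded. Discs carrying energy $2\pi$ then have radii bounded below, so $\ell$ is bounded. ∎

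## 7. Proof of Theorem 4

If $\delta\ge1$, take $U_1=S^2$ and any $\omega_1\in\mathrm{Rat}_d$. Otherwise, Theorem 1 gives $u=R\Phi$ with $\|\nabla R\|^2\le Cd\delta$.

Put $L=C_1\log(d/\eta)$, where $C_1$ is a large absolute constant. Call a quantity *negligible* if it is at most $Cd^Ce^{-cL}$, with constants independent of $C_1$. Since $d/\eta\ge2$, we can choose $C_1$ so that all the negligible quantities below are at most $\eta/100$.

Consider families of pairwise disjoint $L$-necks of $\Phi$ such that each complementary component carries $\Phi$-energy at least $\pi$. The empty family qualifies, and every such family has at most $4d$ complementary components. Choose a family of maximal cardinality, and let the $U_i$ be its components.

Fix one component $U=S^2\setminus(D_1\cup\dots\cup D_m)$. Here $m\le4d$, and the $D_k$ are disjoint closed discs. Each $D_k$ contains another component, so $E(\Phi;D_k)\ge\pi$. Choose neck coordinates $z_k$ with $D_k=\{|z_k|\le1\}$.

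**Step 1: a rational map for $U$.** By Lemma 8, $\Phi$ has oscillation at most $Ce^{-L/2}$ on each $\mathcal A_k=\{|\log|z_k||\le L/2\}$. Rotate the target so that $\sigma(\infty)$ is at distance at least $c/\sqrt d$ from all the sets $\Phi(\mathcal A_k)$. Write $\Phi=\sigma(f)$. On $\mathcal A_k$ the function $f$ is then holomorphic, with oscillation at most $Cde^{-L/2}$.

Split its Laurent series in $z_k$ as $f=P_k+c_k+F_k$, where $P_k$ contains the negative powers and $F_k$ the positive powers. For $n\ne0$, the $n$-th coefficient is at most $Cde^{-L/2}e^{-|n|L/2}$. So $P_k$ has negligible supremum and Dirichlet integral outside $D_k$, and the same holds for $F_k$ on $D_k$. The function $P_k$ is rational, being the sum of the principal parts of $f$ in $D_k$.

Set
$$P=\sum_kP_k,\qquad\psi=\sigma(f-P).$$
On $D_k$ we have $f-P=c_k+F_k-\sum_{l\ne k}P_l$. So $\psi$ has negligible oscillation and energy there. On $U$, the bounds $|P|\le1$ and $|D^2\sigma(w)|\le C/(1+|w|^2)$ give
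$$|\nabla(\Phi-\psi)|\le C|P||\nabla\Phi|+C|\nabla P|.$$
Therefore
$$\|\nabla\psi-\mathbf 1_U\nabla\Phi\|\ \text{ is negligible.}\tag{10}$$

Undo the rotation of the target, and call the resulting map $\psi_i$ when $U=U_i$. By (10), $4\pi\deg\psi_i$ differs negligibly from $E(\Phi;U_i)$. So the degrees $d_i=\deg\psi_i$ are positive and sum to $d$.

**Step 2: $\ell_{3\pi}(\psi)\le2LN$, with $N$ as in (P).** Suppose not. By (P) and (10), there is an annulus $\{e^{-L}<|z|<e^L\}$ with $\Phi$-energy at most $\varepsilon_0$ whose sides $S_\pm$ satisfy
$$E(\Phi;S_\pm\cap U)\ge2\pi.$$
If the circle $\{|z|=1\}$ lay in $U$, we could add it to our family, contradicting maximality. So it meets some $D_k$.

Since $E(\Phi;D_k)>\varepsilon_0$, the disc $D_k$ also meets $S_+$ or $S_-$. It therefore meets every circle $\{|z|=e^s\}$ with $s$ in one of the intervals $[0,L]$ and $[-L,0]$. The disc $D_k^*=\{|z_k|\ge e^L\}$ contains all of $U$ except a set of energy at most $\varepsilon_0$. So $D_k^*$ meets both $S_+$ and $S_-$, and hence all of these circles too.

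Let $\chi$ equal $0$ on $D_k$, $1$ on $D_k^*$, and $L^{-1}\log|z_k|$ in between. On each of the circles above, $\chi$ takes both values $0$ and $1$, so $\int|\partial_\theta\chi|^2d\theta\ge2/\pi$. Thus
$$2\pi/L=\|\nabla\chi\|^2\ge2L/\pi,$$
which is false for $L>\pi$.

**Step 3: conclusion.** By Step 2 and Lemma 9 applied to $\psi_i$, there is $R_i\in SO(3)$ with
$$\int|R-R_i|^2|\nabla\psi_i|^2\le Cd_i\,d\,L\,\|\nabla R\|^2.$$
Put $\omega_i=R_i\psi_i$. The required bounds outside $U_i$ were proved in Step 1. On $U_i$,
$$\nabla(u-\omega_i)=(\nabla R)\Phi+R\nabla(\Phi-\psi_i)+(R-R_i)\nabla\psi_i.$$
Square, integrate and sum over $i$. Using (10) and $\eta\le\delta$, we get
$$\sum_i\int_{U_i}|\nabla(u-\omega_i)|^2\le3\|\nabla R\|^2+\eta+Cd^2L\|\nabla R\|^2\le Cd^3L\,\delta.\qquad∎$$

## 8. Projective spaces and Grassmannians

Realise the Grassmannian $\mathrm{Gr}(k,n)$ as the set of matrices $iP\in\mathfrak u(n)$, where $P$ is a Hermitian projection of rank $k$. Use the Hilbert–Schmidt norm. At a point $u$, the map $X\mapsto[u,X]$ vanishes on the normal space and is the complex structure on the tangent space. The bracket of two tangent vectors is normal, and $|[X,Y]|\le2|X||Y|$.

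The degree of a map $u$ is defined by $2\pi d=\int\langle[u,u_x],u_y\rangle$. Its defect is $\delta(u)=E(u;S^2)-2\pi d$.

**Theorem 10.** *There are constants $\delta_0,C>0$, independent of $k$, $n$ and $d$, with the following property. Every $u\in H^1(S^2,\mathrm{Gr}(k,n))$ of degree $d\ge0$ with $\delta(u)\le\delta_0$ can be written as $u=g\Phi g^{-1}$, where $\Phi$ is holomorphic of degree $d$, $g\in H^1(S^2,U(n))$, and*
$$\|\nabla g\|^2\le C(d+1)\,\delta(u).$$

*Proof.* Define $\Pi$, $H$ and $\mathcal T$ as before, with the bracket in place of the cross product. Again $\|H\|^2=\delta$ and $A=\mathcal T/2$. The derivation of (3) used only the Jacobi identity and the properties just listed, so
$$\Delta b=\operatorname{div}[u,\nabla a]-[u_x,a_x]-[u_y,a_y]+2[H_1,H_2].$$
Solve $\Delta p=\operatorname{div}[u,\nabla a]$ and put $q=b-p$. Then
$$\|H-\nabla q\|\le2A,\qquad\|\Delta q\|_1\le C(\|\nabla u\|A+\delta).$$

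Now define $J(X,Y)=X_1\wedge Y_2+Y_1\wedge X_2$, with values in $\Lambda^2\mathfrak u(n)$. Both (2) and Lemma 5 hold for this $J$, with the same proofs. Hence
$$\delta\le\|J(\nabla q,\nabla q)\|_1+8A\sqrt\delta\le C(\|\nabla u\|A+\delta)^2+8A\sqrt\delta.$$
For $\delta\le\delta_0$ with $\delta_0$ small, this gives $\sqrt\delta\le C\sqrt{d+1}\,\mathcal T(u)$.

Repeat Section 3 with $\Omega=g^{-1}\nabla g$ and $\varphi(s)=\Lambda\sqrt{(d+1)s}$, using
$$\nabla(gug^{-1})=g(\nabla u+[\Omega,u])g^{-1}.$$
Conjugation preserves the degree, by density and because $\pi_2(U(n))=0$. For a minimiser $g$, comparison with the identity gives $\delta(gug^{-1})\le\delta(u)\le\delta_0$. So the inequality above applies to $\Phi=gug^{-1}$. As in Section 3, it forces $H_\Phi=0$, and $\|\nabla g\|\le\varphi(\delta(u))$.

Finally, $\Phi$ minimises the energy in its degree, so it is weakly harmonic and therefore smooth [H]. Since $H_\Phi=0$, it is holomorphic. Replacing $g$ by $g^{-1}$ completes the proof. ∎
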